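\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\title{Hadamard Difference Sets with a Prescribed Direct Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
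Schmidt recently determined the abelian $2$-groups $H$ for which $\Z_3^2\times H$ contains a
Hadamard difference set (HDS) with a non-naive character value. We obtain such difference sets
with $\Z_3^2$ replaced by any finite group $P$ of order $m^2$, where $m$ is not a power of $2$.
There is a constant $c=c(P)$ such that $P\times H$ contains a non-naive HDS whenever $H$ is abelian
of order $2^{2d+2}$ and rank at least $c$, and $2^c\le\exp H\le2^{d-c}$.
For abelian $p$-groups $P$ that are cyclic or have exponent at most $m$, we find the exact lower
threshold. It follows that abelian HDSs of order $(2^dm)^2$ exist for every odd $m$ and all large
$d$, and that Lander's conjecture fails for every odd prime.
The main tool is a theorem that prescribes the value distributions of a function on $\F_2^n$ and
of its Walsh transform simultaneously.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

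\section{Introduction}\label{sec:intro}

Let $G$ be a group of order $4u^2$. A subset $D$ of size $2u^2-u$ is a
\emph{Hadamard difference set (HDS)} of order $u^2$ if every nonidentity element of $G$ can be
written as $xy^{-1}$ with $x,y\in D$ in exactly $u^2-u$ ways. For every nontrivial linear
character $\chi$ of $G$, the value $\chi(D)=\sum_{x\in D}\chi(x)$ then has modulus $u$.
In the terminology of \cite{schmidt}, this value is \emph{naive} if it is divisible by $u$,
and $D$ is \emph{non-naive} if one of its values is not naive.

\medskip

The abelian groups known so far to contain a HDS have the form
\begin{equation}\label{eq:known}
\Z_{3^{a_1}}^2\times\dots\times\Z_{3^{a_r}}^2\times\Z_{p_1}^4\times\dots\times\Z_{p_s}^4\times H,
\qquad |H|=2^{2d+2},\quad \exp H\le2^{d+2},
\end{equation}
where the $p_i$ are odd primes; see \cite{turyn84,davis,xia,kraemer,adjs,wx,chen} and
\cite[Ch.~VI, Thm.~12.15]{bjl}. In all of them the squarefree part of $u$ divides $6$.
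The first non-naive abelian HDSs were found by Schmidt \cite{schmidt}, who proved that, for $d\ge1$
and $H$ abelian of order $2^{2d+2}$, the group $\Z_3^2\times H$ contains one if and only if
$8\le\exp H\le2^{d+2}$. These groups already belong to the list \eqref{eq:known}.
We show that non-naive values lead far beyond this list: the first factor can be arbitrary.

For an odd prime $p$, let $f_p$ be the largest power of $2$ dividing $p+1$.
Given an integer $m$ that is not a power of $2$, let $f$ be the maximum of $f_p$ over the odd primes
$p\mid m$. For an abelian $2$-group $H$, written multiplicatively, put
\[
H^{(f)}=\{h^f:h\in H\},\qquad q(H)=|H^{(f)}|.
\]
We call $H$ \emph{$c$-wide} if $|H|=2^{2d+2}$ for some $d$, the rank of $H$ is at least $c$, and
$\exp H\le2^{d-c}$.

\begin{theorem}\label{thm:main}
Let $P$ be a finite group of order $m^2$, where $m$ is not a power of $2$.
There is a constant $c$ such that $P\times H$ contains a non-naive HDS for every $c$-wide
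abelian group $H$ with $q(H)\ge2m$. In particular, this holds for all abelian $H$ of order
$2^{2d+2}$ and rank at least $c$ with
\[
2fm\ \le\ \exp H\ \le\ 2^{d-c}.
\]
\end{theorem}

For abelian $p$-groups we can be more precise.

\begin{theorem}\label{thm:sharp}
Let $p$ be an odd prime and $P$ an abelian $p$-group of order $m^2>1$.
There is a constant $c$ such that the following hold for every $c$-wide abelian group $H$.
\begin{enumerate}
\item[(a)] If $\exp P\le m$, then $P\times H$ contains a HDS with a character value not divisible by
$m$ if and only if $\exp H\ge2f_p$.
\item[(b)] If $P$ is cyclic, then $P\times H$ contains a HDS if and only if $q(H)>m$.
\item[(c)] If $\exp P>m$, then $q(H)\ge(\exp P)/m$ is necessary and $q(H)\ge2(\exp P)/m$ is sufficient
for $P\times H$ to contain a HDS.
\end{enumerate}
Under each of the sufficient conditions the HDS can be chosen non-naive.
\end{theorem}

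For $p=3$, the threshold in (a) is the number $8$ of Schmidt's theorem.
If $P=\Z_m\times P'$ with $P'$ noncyclic, then no HDS at all exists below that threshold
\cite{adj}, so (a) decides existence for these groups.

Lander \cite{lander} conjectured that, if an abelian group $G$ contains a nontrivial difference set of
order $n$ and the prime $p$ divides both $n$ and $|G|$, then the Sylow $p$-subgroup of $G$ is not cyclic.
This is known when $n$ is a power of a prime larger than $3$ \cite{lms}, and for HDSs of order at
most $529$ \cite{flss}. Taking $H=\Z_{2^a}\times\Z_2^{2d+2-a}$ above, with $a$ fixed and $d$ large,
we obtain the following.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(a)] For every odd $m$ and all sufficiently large $d$, there is an abelian HDS of order $(2^dm)^2$.
For instance, $\Z_5^2\times\Z_4\times\Z_2^{2n}$ contains a HDS for all large $n$.
\item[(b)] Lander's conjecture is false for every odd prime $p$.
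For instance, $\Z_9\times\Z_{16}\times\Z_2^{2n}$ contains a HDS for all large $n$.
\end{enumerate}
\end{corollary}

Part (a), which is classical for $m=1$, is an analogue for abelian difference sets of the asymptotic
existence theorems for Hadamard matrices \cite{seberry} and cocyclic Hadamard matrices \cite{dls}.

\medskip

The necessary conditions in Theorem~\ref{thm:sharp} are due to Turyn \cite{turyn} and hold for all
$H$. They rest on his self-conjugacy lemma: if $\alpha\in\Z[\zeta_k]$, where $\zeta_k=e^{2\pi i/k}$,
if $p^{2a}\mid\alpha\overline\alpha$, and if some power of the prime $p$ is $-1$ modulo the $p$-free
part of $k$, then $p^a\mid\alpha$. Let $D$ be a HDS in $P\times H$, with $P$ as in
Theorem~\ref{thm:sharp}. Since $p\equiv-1\pmod f$, the lemma shows that $m\mid\chi(D)$ whenever $\chi$
is trivial on $H^{(f)}$. This gives the necessity in (a).
Next, let $\psi$ be a character of $P$ of order $\exp P$. For each coset $C$ of $H^{(f)}$ in $H$, put
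$\alpha_C=\sum\psi(w)$, summed over the $(w,h)\in D$ with $h\in C$.
By Fourier inversion on $H/H^{(f)}$, all $\alpha_C$ are divisible by $m$, and one of them is nonzero.
Each coordinate of $\alpha_C$ in the power basis is a difference of two integers between $0$ and
$q(H)|\ker\psi|$. Hence $m\le q(H)m^2/\exp P$, which gives the necessity in (b) and (c).

The same argument for the prime $2$, applied to a character of $H$ of order $\exp H$, shows that
$\exp H\le2^{d+2}m^2$ whenever $|P|=m^2$, $|H|=2^{2d+2}$ and $P\times H$ contains a HDS.
So our upper bound on $\exp H$ is best possible up to a factor depending on $P$.
We have not been able to remove the condition on the rank of $H$, and the constant $c$ produced by
the proof is very large. For $P=\Z_3^2$, the theorem of \cite{schmidt} therefore remains the more
precise one.

\medskip

It remains to prove the existence statements. A HDS in $K\times\Z_2^n$ amounts to a function on
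$\F_2^n$ whose values are $\pm1$ vectors indexed by $K$, and whose Walsh transform takes values with
perfect autocorrelation. In Section~\ref{sec:frame} we show that, for large $n$, the distributions
of a function and its transform are constrained only by their spans and second moments.
This is the main new ingredient. Section~\ref{sec:supply} provides the vectors needed to meet these
two constraints. Non-naive values enter here, as they remove the divisibility by $m$ that would
otherwise restrict the span. Section~\ref{sec:seeds} builds seeds on groups
$P\times A\times\Z_2^n$. Section~\ref{sec:closure} passes from the seeds to all wide groups by the
recursion of Davis and Jedwab \cite{dj}, in a form close to the one used in \cite{schmidt}.
No computer calculation is needed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Walsh Transform Framework}\label{sec:frame}

Throughout the paper, $R=\Z[1/2]$, and the elements of $R$ are called \emph{dyadic}.
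In this section $X$ is a finite set and $V=\R^X$. For $v,w\in V$, we write $v\otimes w$ for the matrix
with entries $v(x)w(y)$.

\begin{definition}\label{def:law}
\begin{enumerate}
\item[(i)] The \emph{Walsh transform} of $\phi:\F_2^n\to V$ is
$\wh\phi(y)=2^{-n/2}\sum_x(-1)^{x\cdot y}\phi(x)$.
\item[(ii)] A \emph{law} is a finitely supported probability measure on $V/\{\pm1\}$ with dyadic weights.
We write $[v]=[-v]$ for the point mass at $\pm v$. The \emph{second moment} of the law
$\sum t_v[v]$ is $\sum t_v\,v\otimes v$. The \emph{law of $\phi$} is $2^{-n}\sum_x[\phi(x)]$.
\item[(iii)] A pair of laws $(\mu,\nu)$ is \emph{realizable} if, for some $n$, there is
$\phi:\F_2^n\to V$ such that $\phi$ has law $\mu$ and $\wh\phi$ has law $\nu$.
\end{enumerate}
\end{definition}

\begin{theorem}[Realization]\label{thm:real}
Let $\mu$ and $\nu$ be laws supported on $R^X$. If they have the same second moment and their
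supports span the same $R$-module, then $(\mu,\nu)$ is realizable.
\end{theorem}

We shall change the law of $\phi$ step by step while keeping the law of $\wh\phi$ fixed.
The following lemma makes this possible. It says that any permutation of $\F_2^n$ describes the
overlap of two tilings of a larger space by affine copies of $\F_2^n$.

\begin{lemma}[Double tiling]\label{lem:tiling}
Let $n\ge1$, $E=\F_2^n$, and let $\sigma$ be a permutation of $E$. There are a finite
$\F_2$-space $Y$ and injective affine maps $\alpha_y,\beta_y:E\to E\times Y$, $y\in Y$, such that
\begin{enumerate}
\item[(i)] both $(y,x)\mapsto\alpha_y(x)$ and $(y,x)\mapsto\beta_y(x)$ are bijections
$Y\times E\to E\times Y$;
\item[(ii)] $\alpha_y(x)=\beta_{y'}(x')$ implies $x=\sigma(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=2^n$ and $Y=(\Z/N\Z)^E$, and denote the addition of this group by $\boxplus$.
We also make $Y$ an $\F_2$-space, by applying any fixed bijection $\Z/N\Z\to\F_2^n$ in each coordinate.
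For $x\in E$, define $\iota(x)\in Y$ by
\[
\iota(x)_s=\tfrac12\bigl(1-(-1)^{s\cdot x}\bigr)\in\{0,1\}\qquad(s\in E).
\]
For fixed $y$, the map $x\mapsto y\boxplus\iota(x)$ is injective. It is also affine over $\F_2$:
its $s$-coordinate depends only on the bit $s\cdot x$, and every function of one bit is affine.

Let $g:E\to\{0,1\}$ with $g(0)=0$, and put $t_s=-\sum_x(-1)^{s\cdot x}g(x)\in\Z$.
Fourier inversion gives $\sum_st_s\,\iota(x)_s=(N/2)\,g(x)$.
Let $T_g(y)\in\F_2$ be the leading digit of $\sum_st_sy_s\bmod N$, written with $n$ binary digits.
Then $T_g(y\boxplus\iota(x))=T_g(y)+g(x)$. Applying this to the $n$ coordinates of
$\sigma(x)+\sigma(0)$, we obtain a map $T:Y\to E$ with
\[
T(y\boxplus\iota(x))=T(y)+\sigma(x)+\sigma(0)\qquad(y\in Y,\ x\in E).
\]
Now set
\[
\alpha_y(x)=\bigl(x+T(y),\ y\bigr),\qquad
\beta_y(x)=\bigl(\sigma(0)+T(y),\ y\boxplus\iota(x)\bigr).
\]
These maps are injective and affine in $x$. The function $\Theta(x,y)=x+T(y)$ satisfies
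$\Theta(\alpha_y(x))=x$ and $\Theta(\beta_y(x))=\sigma(x)$, which proves (ii).
From either $\alpha_y(x)$ or $\beta_y(x)$ we can recover $x$ by applying $\Theta$, and then $y$ from the
second coordinate. So both maps in (i) are injective, hence bijective.
\end{proof}

A \emph{butterfly} is the passage from a law $\mu$ to a law $\mu'$, where
\[
\mu=\sum_it_i\bigl([a_i]+[b_i]\bigr),\qquad
\mu'=\sum_it_i\Bigl(\Bigl[\frac{a_i+b_i}{\sqrt2}\Bigr]+\Bigl[\frac{a_i-b_i}{\sqrt2}\Bigr]\Bigr),
\]
with $a_i,b_i\in V$ and positive dyadic $t_i$. The reverse passage is again a butterfly.
In the next proof, each tiling is used as in the Maiorana--McFarland construction \cite{mcfarland};
for its extension to partitions into affine subspaces, compare \cite{agievich}.

\begin{lemma}\label{lem:butterfly}
If $(\mu,\nu)$ is realizable and $\mu'$ arises from $\mu$ by a butterfly, then $(\mu',\nu)$ is realizable.
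\end{lemma}

\begin{proof}
Let $\phi:E=\F_2^n\to V$ realize $(\mu,\nu)$. Multiplying $\phi$ by $(-1)^{x'x''}$ in two new variables
changes neither law, so we may assume that all $2^nt_i$ are integers.
Split $E$ into pairs such that, for each $i$, there are $2^nt_i$ pairs assigned to $i$ on which $\phi$ takes
the values $\pm a_i$ and $\pm b_i$. Let $\sigma$ interchange the two points of every pair, and apply
Lemma~\ref{lem:tiling}. Define $\Psi_0,\Psi_1:(E\times Y)\times Y\to V$ by
\[
\Psi_0(\alpha_y(x),w)=(-1)^{w\cdot y}\phi(x),\qquad
\Psi_1(\beta_y(x),w)=(-1)^{w\cdot y}\phi(x).
\]
Summing over $w$ first, we get
\[
\wh{\Psi_0}(\xi,\eta)=|E|^{-1/2}\sum_{x\in E}(-1)^{\xi\cdot\alpha_\eta(x)}\phi(x)
=\pm\wh\phi(L_\eta^{\mathsf T}\xi),
\]
where $L_\eta$ is the linear part of $\alpha_\eta$. Since $L_\eta^{\mathsf T}$ is surjective,
$\wh{\Psi_0}$ has law $\nu$. In the same way, $\wh{\Psi_1}$ has law $\nu$.
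With one more variable $j\in\F_2$, put
\[
\Phi(\,\cdot\,,j)=\frac{\Psi_0+(-1)^j\Psi_1}{\sqrt2}.
\]
Then $\wh\Phi(\,\cdot\,,j)=\wh{\Psi_j}$, so $\wh\Phi$ has law $\nu$.
At the point $(\alpha_y(x),w)$ we have $\Psi_0=\pm\phi(x)$ and, by Lemma~\ref{lem:tiling}(ii),
$\Psi_1=\pm\phi(\sigma(x))$. Whatever these two signs are, the two corresponding values of $\Phi$ are,
up to sign, $(\phi(x)+\phi(\sigma(x)))/\sqrt2$ and $(\phi(x)-\phi(\sigma(x)))/\sqrt2$.
Every $x$ occurs equally often, so $\Phi$ has law $\mu'$.
\end{proof}

The remaining step is algebraic. It plays the role that exact synthesis by Hadamard gates
plays for dyadic orthogonal matrices \cite{agr}.

\begin{lemma}\label{lem:connect}
Two laws $\mu,\nu$ as in Theorem~\ref{thm:real} are connected by finitely many butterflies.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the common span, a free $R$-module of finite rank. A \emph{move} is the passage,
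in either direction, between two laws
\[
\rho+t\bigl(2[a]+2[b]\bigr)\qquad\text{and}\qquad\rho+t\bigl([a+b]+[a-b]+2[0]\bigr),
\]
where $a,b\in\Lambda$, $t>0$ is dyadic and $\rho$ is a nonnegative measure.
Every move is a composition of two butterflies. Indeed, on $\rho$ use
$(v,v)\mapsto(\sqrt2v,0)\mapsto(v,v)$, and on the rest use
\[
(a,a),\ (b,b)\ \longmapsto\ (\sqrt2a,0),\ (\sqrt2b,0),\qquad
(\sqrt2a,\sqrt2b),\ (0,0)\ \longmapsto\ (a+b,a-b),\ (0,0).
\]
Write $\approx$ for the equivalence relation generated by moves.
It is preserved by averaging both sides with a fixed law. We show $\mu\approx\nu$ in three steps.

\emph{Step 1.} Put $r(a,b)=[a+b]+[a-b]+2[0]-2[a]-2[b]$, and let $\mathcal N$ be the $R$-span of all
$r(a,b)$ with $a,b\in\Lambda$. We claim that $\mu-\nu\in\mathcal N$.
The function $Q(v)=[v]-[0]\bmod\mathcal N$ is even and satisfies the parallelogram law
$Q(a+b)+Q(a-b)=2Q(a)+2Q(b)$. We polarize it as in \cite{jvn}. The symmetric function
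$\gen{a,b}=\frac14(Q(a+b)-Q(a-b))$ is odd in each argument, and the parallelogram law gives
\[
\gen{a,a}=Q(a),\qquad \gen{a+b,v}+\gen{a-b,v}=2\gen{a,v}.
\]
Interchanging $a$ and $b$ in the second identity and adding shows that $\gen{\cdot,\cdot}$ is biadditive,
hence $R$-bilinear. For a basis $v_1,\dots,v_k$ of $\Lambda$ we therefore have
$Q(\sum x_iv_i)=\sum x_ix_j\gen{v_i,v_j}$.
As the second moments agree, each $x_ix_j$ has the same mean under $\mu$ and $\nu$.
So does $Q$, and the claim follows because $\mu$ and $\nu$ both have mass $1$.

\emph{Step 2.} Let $\Sigma$ be the set of $v\in\Lambda$ that have positive weight in some law
$\approx\mu$. By repeated averaging, every finite subset of $\Sigma$ lies in the support of a single
law $\approx\mu$. A move with small $t$ now shows that $a,b\in\Sigma$ implies $a\pm b,\,0\in\Sigma$.
The move replacing $t([a]+3[0])$ by $4t[a/2]$ shows that $a/2\in\Sigma$.
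Thus $\Sigma$ is an $R$-module containing the support of $\mu$, and $\Sigma=\Lambda$.

\emph{Step 3.} Write $\mu-\nu=\sum_{i=1}^kt_i\,r(a_i,b_i)$ with $t_i\in R$. Choose $\mu'\approx\mu$ whose
support contains all the vectors $0,a_i,b_i,a_i\pm b_i$. For a power $N$ of $2$, put
\[
\rho_j=\frac12\mu'+\frac12\Bigl(\Bigl(1-\frac jN\Bigr)\mu+\frac jN\,\nu\Bigr),\qquad 0\le j\le N.
\]
The weights of these vectors in $\rho_j$ have a positive lower bound independent of $j$ and $N$,
and $\rho_j-\rho_{j+1}=\sum_i(t_i/2N)\,r(a_i,b_i)$. For large $N$, we can thus go from $\rho_j$ to
$\rho_{j+1}$ in at most $k$ moves. Hence $\mu\approx\rho_0\approx\rho_N\approx\frac12(\mu+\nu)$.
By symmetry, $\nu\approx\frac12(\mu+\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Take $g:\F_2^n\to V$ with law $\nu$. The function $(-1)^{x\cdot y}g(y)$ on $\F_2^{2n}$ has Walsh
transform $(-1)^{\xi\cdot\eta}g(\xi)$, so $(\nu,\nu)$ is realizable.
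Now apply Lemmas~\ref{lem:connect} and~\ref{lem:butterfly}.
\end{proof}

In applications it is convenient to check positivity and integrality separately.

\begin{corollary}\label{cor:criterion}
Let $\cA,\cB$ be finite subsets of $R^X$ with the same $R$-span. Suppose that the linear system
\begin{equation}\label{eq:system}
\sum_{a\in\cA}t_a=\sum_{b\in\cB}t'_b=1,\qquad
\sum_{a\in\cA}t_a\,a\otimes a=\sum_{b\in\cB}t'_b\,b\otimes b
\end{equation}
has a solution in positive real numbers, and also a solution in dyadic numbers of any sign.
Then there is $\phi:\F_2^n\to\pm\cB$, for some $n$, such that $\wh\phi$ takes values in $\pm\cA$ and
attains every element of $\cA$ up to sign.
\end{corollary}

\begin{proof}
The real solutions form a translate, by a dyadic vector, of a space spanned by integer vectors.
So the dyadic solutions are dense among them, and there is a positive dyadic solution.
Apply Theorem~\ref{thm:real} to $\mu=\sum t'_b[b]$ and $\nu=\sum t_a[a]$.
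\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Supply of Perfect Elements and Sign Vectors}\label{sec:supply}

From now on, $P$ is a group of order $m^2$, where $m$ is not a power of $2$, and $f$ is as in
Section~\ref{sec:intro}. We regard $x=\sum x(g)g\in\R[G]$ also as a vector indexed by $G$, and identify
a subset of $G$ with the sum of its elements. Put
\[
x^*=\sum x(g)g^{-1},\qquad x^{[2]}=\sum x(g)^2g,\qquad e_L=L/|L|\quad(L\le G).
\]
An element $x\in R[G]$ is \emph{perfect} if $xx^*=|G|$; then also $x^*x=|G|$.
We write $\cO$ for the ring generated by $1/2$ and all algebraic integers.

Our first lemma will take care of the diagonal entries in \eqref{eq:system}.

\begin{lemma}\label{lem:diag}
The $R$-span $J$ of the elements $g^{[2]}$, with $g\in R[P]$ perfect, contains $m^2$ and $P$.
\end{lemma}

\begin{proof}
Left translates of perfect elements are perfect, so $J$ is a left ideal. Taking $g=m$ gives $m^2\in J$.
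Let $p$ be an odd prime dividing $m$, and write $m=rk$, where $k$ is the $p$-part of $m$.
Let $S$ be a Sylow $p$-subgroup of $P$ and $L$ a normal subgroup of $S$ of order $k$.
Since $e_L$ is a central idempotent of $\Q[S]$, the elements
\[
m(1-e_L\pm we_L)=r(k-L\pm wL),\qquad w\in S,
\]
are perfect. For $g=r(k-2L)$ we have $g^{[2]}=m^2+4r^2(L-k)$, so $r^2(L-k)\in J$.
Multiplying by $k$ and adding $m^2$ gives $r^2kL\in J$.
For $g=r(k-L+wL)$ with $w\notin L$ we have
\[
g^{[2]}=m^2+2r^2(L-k)+r^2(wL-L),
\]
so $r^2(wL-L)\in J$. Summing over the $k$ cosets of $L$ in $S$ and adding $r^2kL$, we find $r^2S\in J$,
and hence $r^2P\in J$. As $p$ varies, the numbers $r^2$ have no common odd prime factor. Thus $P\in J$.
\end{proof}

The second lemma is the source of the non-naive values. It uses the classical Eisenstein sums
\cite[Ch.~12]{bew}.

\begin{lemma}\label{lem:gamma}
Let $A$ be an abelian $2$-group and $\eps=e_{A^{(f)}}$. There is $\gamma\in R[A]$ with
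\[
\gamma\gamma^*=m^2,\qquad \eps\gamma=m\eps,\qquad 1-\eps\in\gamma R[A]+\gamma^*R[A].
\]
Moreover, $\chi(\gamma)\notin m\cO$ for every character $\chi$ of $A$ that is nontrivial on $A^{(f)}$.
\end{lemma}

\begin{proof}
Let $p$ be an odd prime dividing $m$. As $2f_p\mid p^2-1$, there is a character $\theta$ of
$\F_{p^2}^*$ of order $2f_p$. It is nontrivial on $\F_p^*$, because $2f_p\nmid p+1$.
Put $\pi_p=\sum_{\operatorname{Tr}x=1}\theta(x)\in\Z[\zeta_{2f}]$.
The nonzero elements of trace zero form a coset of $\F_p^*$, on which $\theta$ sums to zero. Hence
\[
\sum_{x\in\F_{p^2}^*}\theta(x)\zeta_p^{\operatorname{Tr}x}=\pi_p\sum_{x\in\F_p^*}\theta(x)\zeta_p^{x}.
\]
The two Gauss sums have absolute values $p$ and $\sqrt p$, so $\pi_p\overline{\pi_p}=p$.
Since $p$ is unramified in $\Z[\zeta_{2f}]$, the elements $\pi_p$ and $\overline{\pi_p}$ are coprime.
Write $m=2^j\prod p^{a_p}$ and put $\gamma_0=2^j\prod\pi_p^{2a_p}$.
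Then $\gamma_0\overline{\gamma_0}=m^2$, and $\gamma_0,\overline{\gamma_0}$ generate the unit ideal of
$R[\zeta_{2f}]$.

Since $|A|$ is a unit of $R$, the ring $R[A]$ is the product of the rings $R[\chi(A)]$, where $\chi$ runs over
representatives of the Galois classes of characters. We have $\chi(\eps)=1$ if $\chi$ has order at
most $f$, and $\chi(\eps)=0$ otherwise. Give $\gamma$ the component $m$ in the first case and
$\gamma_0$ in the second. The three displayed properties hold in every component.
If $\chi(\eps)=0$, then $\chi(\gamma)$ and its complex conjugate generate the unit ideal of $\cO$.
As $m$ is not a unit of $\cO$, this gives $\chi(\gamma)\notin m\cO$.
\end{proof}

The third lemma will take care of the off-diagonal entries. It rests on the simplest case of the
description of null designs in \cite{gj}.

\begin{lemma}\label{lem:balanced}
Let a finite set $X$ be partitioned into classes of the same even size, and let $\cB_0$ consist of the
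vectors in $\{\pm1\}^X$ with sum zero on every class.
\begin{enumerate}
\item[(a)] The $R$-span of $\cB_0$ consists of all vectors in $R^X$ with sum zero on every class.
\item[(b)] Let $M$ be a symmetric matrix over $R$ with constant diagonal, each row of which has sum zero on
every class. Then $M$ lies in the $R$-span of $\{b\otimes b:b\in\cB_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify points with unit vectors. If $x\ne x'$ lie in one class, then $2(x-x')$ is a difference of two
elements of $\cB_0$. This proves (a).

For (b), subtract a multiple of one $b\otimes b$ to make the diagonal of $M$ zero.
Let $v=x-x'$ and $w=y-y'$, where the four points are distinct, $x,x'$ lie in one class, and $y,y'$ lie in
one class. There is a vector $b_0$ such that all four vectors $b_0\pm v\pm w$ lie in $\cB_0$.
The alternating sum of their tensor squares is $4(v\otimes w+w\otimes v)$.
We may therefore subtract multiples of $v\otimes w+w\otimes v$ from $M$.

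A block of $M$ belonging to two different classes has zero row and column sums, so it can be cleared in
this way. Consider the block of a single class $\{x_1,x_2,\dots\}$.
Use $v=x_i-x_1$, $w=x_j-x_2$ to clear the entries $(x_i,x_j)$ with $3\le i<j$.
Then use $v=x_1-x_2$, $w=x_j-x_3$ to clear the entries $(x_1,x_j)$ with $j\ge4$.
The row sums now force the entries $(x_2,x_j)$ with $j\ge4$ to vanish.
What is left is a symmetric matrix on at most three points with zero diagonal and zero row sums,
and such a matrix is zero.
\end{proof}

Lemma~\ref{lem:gamma} gives nothing for characters that are trivial on $A^{(f)}$.
These characters see only the sums over cosets of $A^{(f)}$, and the next definition records what we
need from those sums.

\begin{definition}\label{def:adm}
A power $q\ge2$ of $2$ is \emph{admissible} if there is a left ideal $\fa$ of $R[P]$, containing $m$ and
generated by perfect elements, with the following properties. Let $\cS$ be the set of elements of $\fa$
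whose coefficients are even integers in $[-q,q]$. Then
\begin{enumerate}
\item[(i)] $\cS$ spans $\fa$ over $R$;
\item[(ii)] $m\otimes m$ lies in the $R$-span of $\{s\otimes s:s\in\cS\}$, where $m$ is viewed in $R[P]$;
\item[(iii)] some probability distribution with support $\cS$ and real weights has second moment $qI$.
\end{enumerate}
\end{definition}

\begin{proposition}[Supply]\label{prop:adm}
A power $q$ of $2$ is admissible in each of the following cases:
\begin{enumerate}
\item[(a)] $q\ge2m$;
\item[(b)] $P$ is an abelian $p$-group and $q\ge2k$, where $k=\max\{1,(\exp P)/m\}$;
\item[(c)] $P$ is a cyclic $p$-group and $q>m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a test for (iii). Suppose that a group $\Gamma$ of signed permutation matrices preserves
$\cS$, and that $\R[P]$ is an orthogonal sum of $\Gamma$-invariant subspaces $V_j$, with projections
$\Pi_j$. Suppose that every symmetric matrix commuting with $\Gamma$ is a combination of the $\Pi_j$,
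and that each $V_j$ contains some $s_j\in\cS$ whose coefficients have mean square $\lambda_j>q$.
Then (iii) holds. To see this, note that the uniform distribution on the orbit $\Gamma s_j$ has second
moment $\lambda_jm^2\Pi_j/\dim V_j$, and that the uniform distribution on $\cS$ has a second moment of the
form $\sum\theta_j\Pi_j$. Mix these distributions with the weights
$(q-\delta\theta_j)\dim V_j/(\lambda_jm^2)$ and $\delta$, respectively.
For small $\delta>0$ the weights are positive and have sum less than $1$.
Put the remaining mass on $0\in\cS$.

\medskip

(a) Take $\fa=mR[P]$. The elements $2mw$, $w\in P$, lie in $\cS$, which gives (i) and (ii).
For (iii), let $\Gamma$ consist of all signed permutations, $V_1=\R[P]$ and $s_1=\ell P$, where $\ell$ is
the largest multiple of $2m$ not exceeding $q$. Then $\lambda_1=\ell^2>q^2/4>q$.

\medskip

(b) Let $\mathcal L$ consist of the subgroups $L$ such that either $|L|=m$, or $|L|<m$ and $P/L$ is cyclic.
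For these, $m/|L|$ divides $k$. Let $\fa$ be generated by the elements $me_L$ with $L\in\mathcal L$.
We claim that $me_L\in\fa$ whenever $|L|\le m$, and argue by downward induction on $|L|$.
If $L\notin\mathcal L$, then $|L|<m$ and $P/L$ has a subgroup $U/L\cong\Z_p^2$.
The subgroups $L_0,\dots,L_p$ strictly between $L$ and $U$ satisfy
\[
me_L=\sum_{i=0}^pme_{L_i}-pme_U,
\]
and $pme_U$ is a sum of translates of $me_{L_0}$. This proves the claim.
In particular $m\in\fa$, and $\fa$ is generated by the perfect elements $m$ and $m-2me_L$, $L\in\mathcal L$.

Let $g,g'$ be translates of elements $me_L$ with $L\in\mathcal L$, possibly for different $L$.
Their coefficients are integers in $[0,k]$, so $2g$ and $2(g-g')$ lie in $\cS$. This gives (i).
It also shows that the span in (ii) contains $g\otimes g$ and $g\otimes g'+g'\otimes g$, hence
$x\otimes x$ for all $x\in\fa$.

For (iii), let $\Gamma$ be generated by the translations and the maps $w\mapsto w^j$ with $p\nmid j$.
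For each $L$ with $P/L$ cyclic, let $V_L$ be spanned by the real and imaginary parts of the characters
with kernel $L$. A matrix commuting with $\Gamma$ is diagonal in the basis of characters and scalar on
each $V_L$. Note that $kL\in\fa$, since either $L\in\mathcal L$ or $L$ is a union of cosets of a subgroup
of order $m$. Let $\ell$ be the largest multiple of $2k$ not exceeding $q$, so that $q\le2\ell-2$.
For $L=P$, take $s_L=\ell P$. Otherwise let $L'/L$ be the subgroup of order $p$ of $P/L$.
Then $V_L$ consists of the vectors that are constant on the cosets of $L$ and have sum zero on the cosets
of $L'$. Within each coset of $L'$, let $s_L$ be $\ell$ on $(p-1)/2$ cosets of $L$, $-\ell$ on $(p-1)/2$
others, and $0$ on the last one. In all cases $\lambda_L\ge\frac23\ell^2>2\ell-2\ge q$.

\medskip

(c) By (a), we may assume $q<2m$. Let $L$ be the subgroup of order $m$, and let $\fa$ be generated by
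the perfect elements $m$ and $m-2L$. An element of $\Z[P]$ lies in $\fa$ if and only if its coefficients
are constant modulo $m$ on every coset of $L$. For $t=m\pm1$, the set $\cS$ contains the translates of $2L$,
$tL$ and $2m-tL$. This gives (i). The span in (ii) contains
\[
M_t=(2m-tL)\otimes(2m-tL)-tL\otimes tL=4\,m\otimes m-2t\,(m\otimes L+L\otimes m),
\]
and hence $(m+1)M_{m-1}-(m-1)M_{m+1}=8\,m\otimes m$.

For (iii), let $\Gamma$ be generated by the sign changes of whole cosets of $L$ and by all permutations that
preserve the partition into these cosets. Let $V_1$ consist of the vectors constant on each coset, and
$V_2$ of those with sum zero on each coset. Take $s_1=qP$. On each coset, let $s_2$ have $(m+1)/2$
coefficients equal to $m-1$ and $(m-1)/2$ coefficients equal to $-(m+1)$.
Then $\lambda_1=q^2>q$ and $\lambda_2=m^2-1>2m>q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

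\section{Seeds}\label{sec:seeds}

Let $A$ be an abelian $2$-group and $K=P\times A$. We extend characters of $A$ to $K$ by making them
trivial on $P$. An element $F\in R[K]$ is a \emph{binary array} if all its coefficients are $\pm1$,
and it is \emph{non-naive} if $\chi(F)\notin m\cO$ for some character $\chi$ of $A$.
For an involution $z\in A$, we call $F$ \emph{$z$-perfect} if
\[
FF^*=|K|(1-z).
\]
In that case $(1+z)F$ has norm zero, so $zF=-F$.
We need seeds of both kinds, perfect and $z$-perfect.

\begin{lemma}\label{lem:assembly}
Let $\cA,\cB\subset R[K]$ satisfy the hypotheses of Corollary~\ref{cor:criterion}.
Suppose that $\cB$ consists of binary arrays, that all elements of $\cA$ are perfect
(respectively, $z$-perfect), and that one of them is non-naive.
Then, for all large even $n$, the group $K\times\Z_2^n$ carries a non-naive binary array that is perfect
(respectively, $z$-perfect).
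\end{lemma}

\begin{proof}
Take $\phi$ from Corollary~\ref{cor:criterion}, identify $\F_2^n$ with $\Z_2^n$, and put
$F=\sum_x\phi(x)\,x$. This is a binary array. Applying the character $x\mapsto(-1)^{x\cdot y}$ to the factor
$\Z_2^n$ sends $F$ to $2^{n/2}\wh\phi(y)\in\pm2^{n/2}\cA$. These images have integer coefficients, so $n$ is
even. They determine $FF^*$, which therefore has the required value, and one of them is non-naive.
To increase $n$ by $2$, multiply $F$ by the perfect array $1+x+y-xy$ on $\gen{x,y}\cong\Z_2^2$.
\end{proof}

We use the following observation twice. For $a\in R[K]$, the $(x,y)$ entry of the matrix
\begin{equation}\label{eq:orbit}
\frac1{|K|}\sum_{g\in K}ga\otimes ga
\end{equation}
is the coefficient of $x^{-1}y$ in $a^*a/|K|$.

\subsection{The $z$-perfect seeds}

\begin{theorem}\label{thm:twisted}
Suppose that $|A|/2$ is a square and that $z\in A^{(f)}$ is an involution.
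For all large even $n$, the group $P\times A\times\Z_2^n$ carries a non-naive $z$-perfect binary array.
\end{theorem}

\begin{proof}
Put $\kappa=\sqrt{|A|/2}$, a power of $2$. By Lemma~\ref{lem:diag}, $P=\sum t_ig_i^{[2]}$ with $t_i\in R$ and
perfect $g_i\in R[P]$. Comparing coefficient sums gives $\sum t_i=1$.
With $\gamma$ from Lemma~\ref{lem:gamma}, let $\cA$ consist of the left translates of
\[
\kappa(1-z)\gamma,\qquad \kappa(1-z)\gamma^*,\qquad a_i=\kappa(1-z)g_i.
\]
All of these satisfy $aa^*=a^*a=|K|(1-z)$, and the first is non-naive.
Let $\cB$ be the set of binary arrays $b$ with $zb=-b$. This is the set $\cB_0$ of
Lemma~\ref{lem:balanced} for the partition of $K$ into cosets of $\gen z$.
Since $(1-z)(1-\eps)=1-z$, Lemmas~\ref{lem:gamma} and~\ref{lem:balanced}(a) show that both $\cA$ and $\cB$
span $(1-z)R[K]$.

The uniform distributions on $\cA$ and on $\cB$ both have the matrix of multiplication by $1-z$ as their
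second moment; for $\cA$ this follows from \eqref{eq:orbit}. So \eqref{eq:system} has a positive solution.
Next consider
\[
M=\frac1{|A|}\sum_it_i\sum_{h\in A}ha_i\otimes ha_i .
\]
Its diagonal entries over $w\in P$ equal $\sum_it_ig_i(w)^2=1$, and its rows have sum zero on the cosets of
$\gen z$. By Lemma~\ref{lem:balanced}(b), $M=\sum_{b\in\cB}t'_b\,b\otimes b$ with $t'_b\in R$, and the diagonal
gives $\sum t'_b=1$. So \eqref{eq:system} has a dyadic solution, and Lemma~\ref{lem:assembly} applies.
\end{proof}

\subsection{The perfect seeds}

\begin{theorem}\label{thm:plain}
Suppose that $|A|$ is a square and that $q=q(A)$ is admissible.
For all large even $n$, the group $P\times A\times\Z_2^n$ carries a non-naive perfect binary array.
\end{theorem}

\begin{proof}
Let $\fa$ and $\cS$ be as in Definition~\ref{def:adm}. Put $Z=A^{(f)}$, $\eps=e_Z$ and $\kappa=\sqrt{|A|}$,
and choose an involution $z\in Z$. Consider the left ideal
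\[
\Lambda=\fa R[A]+(1-\eps)R[K]=\{x\in R[K]:\eps x\in\fa R[A]\}.
\]

\emph{The set $\cB$.} Let $\cB$ consist of all binary arrays in $\Lambda$.
For a binary array $b$ and a coset $C$ of $Z$ in $A$, define $s_C\in\Z[P]$ by $s_C(w)=\sum_{h\in C}b(w,h)$.
Then $b\in\cB$ if and only if every $s_C$ lies in $\cS$, and every family $(s_C)$ of elements of $\cS$ occurs.
The arrays with all $s_C=0$ form the set $\cB_0$ of Lemma~\ref{lem:balanced} for the partition of $K$ into
cosets of $Z$, so they span $(1-\eps)R[K]$. For $s\in\cS$, choose $b_s\in\cB$ with $s_Z=s$ and all other
$s_C$ zero. Then $\eps b_s=\eps s$. By Definition~\ref{def:adm}(i), $\cB$ spans $\Lambda$.

\emph{The set $\cA$.} By Lemma~\ref{lem:diag},
\[
2P-m^2=\sum_it_ig_i^{[2]}
\]
with $t_i\in R$ and perfect $g_i\in R[P]$; again $\sum t_i=1$. Put
\[
a_i=\kappa\Bigl(m\,\frac{1+z}2+g_i\,\frac{1-z}2\Bigr).
\]
Then $a_i$ is perfect and $\eps a_i=\kappa m\eps$. Let $\cA$ consist of the left translates of the $a_i$,
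of $\kappa\gamma$ and $\kappa\gamma^*$, and of $\kappa g$, where $g$ runs through a finite set of perfect
generators of $\fa$. All these elements are perfect, and they lie in $\Lambda$ because $m\in\fa$.
By Lemma~\ref{lem:gamma}, they span $\Lambda$, and $\kappa\gamma$ is non-naive.

\emph{A positive solution of \eqref{eq:system}.} By \eqref{eq:orbit}, the uniform distribution on $\cA$ has
second moment $I$. Choose the $s_C$ independently from the distribution in Definition~\ref{def:adm}(iii),
which we may assume invariant under $s\mapsto-s$. Then choose $b$ uniformly among the binary arrays with
these sums. Every element of $\cB$ has positive probability.
Let $x\in\{w\}\times C$ and $y\in\{w'\}\times C'$ be distinct. The expectation of $b(x)b(y)$ equals
\[
\frac{\mathbb E\,[s_C(w)s_{C'}(w')]}{q^2}\quad\text{if }(w,C)\ne(w',C'),\qquad
\frac{\mathbb E\,[s_C(w)^2]-q}{q(q-1)}\quad\text{if }(w,C)=(w',C').
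\]
Both expressions vanish, so this distribution also has second moment $I$.

\emph{A dyadic solution of \eqref{eq:system}.} By Definition~\ref{def:adm}(ii),
$m\otimes m=\sum_{s\in\cS}r_s\,s\otimes s$ with $r_s\in R$. Put
\[
M=\frac1{|A|}\sum_it_i\sum_{h\in A}ha_i\otimes ha_i,\qquad
M'=\sum_{s\in\cS}r_s\sum_{h\in A}hb_s\otimes hb_s.
\]
The diagonal of $M'$ is constant. The diagonal entries of $M$ over $w\in P$ are equal to the coefficient of
$w$ in $\frac12\sum_it_i(m^2+g_i^{[2]})=P$, that is, to $1$.
Let $\Pi$ be the matrix of multiplication by $\eps$. Both $M$ and $M'$ commute with the translations by
$A$, hence with $\Pi$. Since $\eps a_i=\kappa m\eps$ and $\eps b_s=\eps s$, we have
\[
\Pi M\Pi=\sum_{h\in A}h\eps m\otimes h\eps m=\Pi M'\Pi .
\]
Therefore $(M-M')\Pi=0$, which says that the rows of $M-M'$ have sum zero on the cosets of $Z$.
By Lemma~\ref{lem:balanced}(b), $M-M'$ is an $R$-combination of matrices $b\otimes b$ with $b\in\cB_0$.
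Thus $M=\sum_{b\in\cB}t'_b\,b\otimes b$ with $t'_b\in R$, and the diagonal gives $\sum t'_b=1$.

The theorem now follows from Lemma~\ref{lem:assembly}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Closure}\label{sec:closure}

The recursion runs most smoothly if all extensions of a group by $\Z_2$ are treated together.

\begin{definition}\label{def:good}
An abelian $2$-group $B$ is \emph{good} if $P\times A$ carries a non-naive $z$-perfect binary array for every
abelian group $A$ and every involution $z\in A$ with $A/\gen z\cong B$.
\end{definition}

Every involution of an abelian $2$-group lies in a cyclic direct factor. So, given $A$ and $z$, we can write
\begin{equation}\label{eq:adapted}
A=\gen{g_0}\times\gen{g_1}\times\dots\times\gen{g_r},\qquad z\in\gen{g_0}.
\end{equation}
If $o_i$ is the order of $g_i$, then the cyclic factors of $A/\gen z$ have orders $o_0/2,o_1,\dots,o_r$.

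\begin{lemma}\label{lem:base}
Let $B_0$ be an abelian $2$-group of square order such that $q(B_0)$ is admissible and every cyclic factor
of $B_0$ has order $2$ or at least $2f$. Then $B_0\times\Z_2^n$ is good for all large even $n$.
\end{lemma}

\begin{proof}
Let $A/\gen z\cong B_0\times\Z_2^n$, and use \eqref{eq:adapted}.
If $o_0=2$, then $A\cong B_0\times\Z_2^n\times\gen z$, and we multiply the array of
Theorem~\ref{thm:plain} by $1-z$.
If $o_0=4$, then $A\cong B_0\times\Z_2^{n-2}\times\gen y\times\gen{g_0}$ with $y$ of order $2$.
Here we multiply the array of Theorem~\ref{thm:plain} by
\[
x=(1-z)\bigl(1+y+g_0(1-y)\bigr),
\]
which has coefficients $\pm1$ on $\gen y\times\gen{g_0}$ and satisfies $xx^*=8(1-z)$.
In both cases the new factor has a character value that is a power of $2$, so the product is non-naive.
In the remaining case $o_0\ge4f$, and $A\cong A_0\times\Z_2^n$ with $z\in A_0^{(f)}$ and $A_0/\gen z\cong B_0$.
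There are only finitely many such pairs $(A_0,z)$, and Theorem~\ref{thm:twisted} applies to each.
\end{proof}

The next lemma combines the lifting and merging constructions of Davis and Jedwab
\cite[Thm.~4.3 and Lem.~2.3]{dj}; compare also \cite[\S2]{schmidt}.

\begin{lemma}\label{lem:grow}
Let $a,b\ge1$ and let $C$ be an abelian $2$-group. If $B'=\Z_{2^{a-1}}\times\Z_{2^{b-1}}\times C$ is good, then
so is $B=\Z_{2^a}\times\Z_{2^b}\times C$.
\end{lemma}

\begin{proof}
Let $A/\gen z\cong B$, and use \eqref{eq:adapted}. Two of the cyclic factors of $A/\gen z$ have the orders
$2^a$ and $2^b$. Let their indices be $i$ and $j$, named so that $i\ne0$.
Let $A'$ be the subgroup of index $2$ obtained by replacing $g_j$ with $g_j^2$; it contains $z$.
Let $y$ be the involution of $\gen{g_i}$. Then $A'/\gen{y,z}\cong B'$.
Hence both $P\times A'/\gen y$ and $P\times A'/\gen{yz}$ carry non-naive $z$-perfect binary arrays.
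Pull them back to binary arrays $F_0$ and $F_1$ on $P\times A'$. Then $yF_0=F_0$ and $yF_1=-F_1$, and
\[
F_0F_0^*=m^2|A'|(1-z)(1+y),\qquad F_1F_1^*=m^2|A'|(1-z)(1-y),\qquad F_0F_1^*=0.
\]
Thus $F=F_0+g_jF_1$ is a binary array on $P\times A$ with $FF^*=m^2|A|(1-z)$.
Let $\chi$ be a character of $A'/\gen y$ at which the first array has a value outside $m\cO$.
At any extension of $\chi$ to $A$, the array $F$ takes twice that value. So $F$ is non-naive.
\end{proof}

\begin{theorem}\label{thm:closure}
If $q$ is admissible, then there is a constant $c$ such that every $c$-wide abelian group $H$ with
$q(H)\ge q$ is good.
\end{theorem}

\begin{proof}
Write $H=\prod_{i=1}^r\Z_{2^{a_i}}$ with all $a_i\ge1$, so that $q(H)=\prod_i\max\{1,2^{a_i}/f\}$.
For a set of at most $\log_2q$ indices $i$, we can choose $\ell_i\le a_i$ with $2^{\ell_i}\ge2f$ such that the
product of the numbers $2^{\ell_i}/f$ is $q$. Let $B_0$ be the product of these groups $\Z_{2^{\ell_i}}$,
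with an additional factor $\Z_2$ if this is needed to make the order a square. Then $q(B_0)=q$.

Only finitely many groups $B_0$ arise as $H$ varies. By Lemma~\ref{lem:base}, there is an even $n$ such that
$B=B_0\times\Z_2^n$ is good for all of them. Choose $c$ such that each of these groups $B$ has rank at most
$c$ and order at most $2^{2c}$.

Now let $H$ be $c$-wide, of order $2^{2d+2}$. Since $r\ge c$, we can put $\ell_i\in\{0,1\}$ for the remaining
indices so that $B\cong\prod_{i=1}^r\Z_{2^{\ell_i}}$. The integers $x_i=a_i-\ell_i$ are nonnegative and have an
even sum $2N$, and
\[
x_i\le d-c<N\qquad\text{for all }i.
\]
List the indices in increasing order, repeating $i$ exactly $x_i$ times.
For $1\le k\le N$, the entries in positions $k$ and $k+N$ are different.
Applying Lemma~\ref{lem:grow} once for each of these $N$ pairs of indices leads from $B$ to $H$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sharp}]
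The necessary conditions were established in Section~\ref{sec:intro}.
Each sufficient condition says that $q(H)\ge q$ for a fixed power $q$ of $2$ that is admissible by
Proposition~\ref{prop:adm}. In Theorem~\ref{thm:sharp}(a) this number is $q=2$, because $\exp H\ge2f$ is
equivalent to $q(H)\ge2$. By Theorem~\ref{thm:closure}, $H$ is good if $c$ is large enough.

Take $A=H\times\gen z$ in Definition~\ref{def:good}. The resulting array has the form $(1-z)F$, where $F$ is a
non-naive perfect binary array on $G=P\times H$. Put $u=2^dm$, so that $FF^*=4u^2$.
After changing the sign of $F$ if necessary, its coefficient sum is $2u$. Write $F=G-2D$ with $D\subset G$. Then
\[
|D|=2u^2-u,\qquad DD^*=u^2+(u^2-u)G,
\]
so $D$ is a HDS of order $u^2$. Finally, let $\chi$ be a character of $H$ with $\chi(F)\notin m\cO$.
It is nontrivial, since $m\mid 2u$. Hence $\chi(D)=-\chi(F)/2$, and this value is not divisible by $m$.
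In particular, $D$ is non-naive.
\end{proof}

\begin{remark}
The rank of $H$ is spent in Lemma~\ref{lem:tiling}, which increases the dimension exponentially at every
butterfly. We do not know whether the hypothesis on the rank can be dropped from
Theorems~\ref{thm:main} and~\ref{thm:sharp}, or how small $d$ can be in Corollary~\ref{cor:main}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{agievich} S.~Agievich, Bent rectangles, in: \emph{Boolean Functions in Cryptology and Information
Security}, IOS Press, 2008, 3--22.

\bibitem{agr} M.~Amy, A.~N. Glaudell, N.~J. Ross, Number-theoretic characterizations of some restricted
Clifford$+T$ circuits, \emph{Quantum} 4 (2020), 252.

\bibitem{adj} K.~T. Arasu, J.~A. Davis, J.~Jedwab, A nonexistence result for abelian Menon difference sets
using perfect binary arrays, \emph{Combinatorica} 15 (1995), 311--317.

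\bibitem{adjs} K.~T. Arasu, J.~A. Davis, J.~Jedwab, S.~K. Sehgal, New constructions of Menon difference sets,
\emph{J. Combin. Theory Ser. A} 64 (1993), 329--336.

\bibitem{bew} B.~C. Berndt, R.~J. Evans, K.~S. Williams, \emph{Gauss and Jacobi Sums}, Wiley, 1998.

\bibitem{bjl} T.~Beth, D.~Jungnickel, H.~Lenz, \emph{Design Theory}, 2nd ed., Cambridge University Press, 1999.

\bibitem{chen} Y.~Q. Chen, On the existence of abelian Hadamard difference sets and a new family of difference
sets, \emph{Finite Fields Appl.} 3 (1997), 234--256.

\bibitem{davis} J.~A. Davis, Difference sets in abelian $2$-groups,
\emph{J. Combin. Theory Ser. A} 57 (1991), 262--286.

\bibitem{dj} J.~A. Davis, J.~Jedwab, A unifying construction for difference sets,
\emph{J. Combin. Theory Ser. A} 80 (1997), 13--78.

\bibitem{dls} W.~de Launey, M.~J. Smith, Cocyclic orthogonal designs and the asymptotic existence of cocyclic
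Hadamard matrices and maximal size relative difference sets with forbidden subgroup of size $2$,
\emph{J. Combin. Theory Ser. A} 93 (2001), 37--92.

\bibitem{flss} T.~Feng, K.~H. Leung, B.~Schmidt, K.~W. Smith, Hadamard difference sets related to Lander's
conjecture, \emph{J. Algebra} 403 (2014), 29--47.

\bibitem{gj} J.~E. Graver, W.~B. Jurkat, The module structure of integral designs,
\emph{J. Combin. Theory Ser. A} 15 (1973), 75--90.

\bibitem{jvn} P.~Jordan, J.~von Neumann, On inner products in linear, metric spaces,
\emph{Ann. of Math.} 36 (1935), 719--723.

\bibitem{kraemer} R.~G. Kraemer, Proof of a conjecture on Hadamard $2$-groups,
\emph{J. Combin. Theory Ser. A} 63 (1993), 1--10.

\bibitem{lander} E.~S. Lander, \emph{Symmetric Designs: An Algebraic Approach}, Cambridge University Press, 1983.

\bibitem{lms} K.~H. Leung, S.~L. Ma, B.~Schmidt, Nonexistence of abelian difference sets: Lander's conjecture for
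prime power orders, \emph{Trans. Amer. Math. Soc.} 356 (2004), 4343--4358.

\bibitem{mcfarland} R.~L. McFarland, A family of difference sets in non-cyclic groups,
\emph{J. Combin. Theory Ser. A} 15 (1973), 1--10.

\bibitem{schmidt} B.~Schmidt, A family of Gauss type Hadamard difference sets, arXiv:2609.07088 (2026).

\bibitem{seberry} J.~Seberry Wallis, On the existence of Hadamard matrices,
\emph{J. Combin. Theory Ser. A} 21 (1976), 188--195.

\bibitem{turyn} R.~J. Turyn, Character sums and difference sets, \emph{Pacific J. Math.} 15 (1965), 319--346.

\bibitem{turyn84} R.~J. Turyn, A special class of Williamson matrices and difference sets,
\emph{J. Combin. Theory Ser. A} 36 (1984), 111--115.

\bibitem{wx} R.~M. Wilson, Q.~Xiang, Constructions of Hadamard difference sets,
\emph{J. Combin. Theory Ser. A} 77 (1997), 148--160.

\bibitem{xia} M.-Y. Xia, Some infinite classes of special Williamson matrices and difference sets,
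\emph{J. Combin. Theory Ser. A} 61 (1992), 230--242.

\end{thebibliography}

\end{document}
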